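# Character sheaves over the integers

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $G$ be a reductive group, possibly disconnected, over an algebraically closed field $\mathbf k$, and let $D$ be one of its components. In [L2, §28] Lusztig defines character sheaves on $D$ and, more generally, parabolic character sheaves on certain varieties $Z_{J,D}$. Each comes from a local system $\mathcal L$ on a torus, and is called unipotent if $\mathcal L$ is trivial.

For connected $G$, the classification shows that the set of unipotent character sheaves does not depend on $\mathbf k$ [L4, §8]. Yet the unipotent classes do depend on $\mathbf k$, as do the supports of the cuspidal character sheaves. We explain this by showing that the character sheaves in different characteristics are the fibres of a single family. There is no condition on the characteristic $p$: it may be bad for $G^0$ and it may divide $|G/G^0|$. The proofs use no classification.

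Let $\Psi$ be the functor of nearby cycles from characteristic $0$ to characteristic $p$. After preparations in Sections 1 and 2, we prove in Section 3:

(a) *$\Psi$ kills a parabolic character sheaf if $p$ divides the order of $\mathcal L$. It maps the remaining ones bijectively onto the parabolic character sheaves in characteristic $p$, and gives an equivalence between the derived categories, ordinary or equivariant, which they generate.*

In Section 4 we show that this bijection respects induction, restriction, cuspidality, convolution and the Hecke algebra traces of [L2, §31]. We also determine the characteristics in which a cuspidal character sheaf has unipotent support. In Section 5 we prove:

(b) *There is a finite set of universally locally acyclic complexes on $Z_{J,D}$ over $\mathbf Z[1/\ell]$ whose restrictions to any geometric fibre are exactly the unipotent parabolic character sheaves of that fibre, each occurring once.*

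For $p$ sufficiently large in terms of $G$ and $\mathcal L$, a comparison with characteristic $0$ follows from the general principles of [BBD, §6]. Descriptions of character sheaves by centres of Hecke categories are given in [BN], [BFO] in characteristic $0$ and in [L3] in characteristic $p$; they do not relate the sheaves in two characteristics geometrically. Nearby cycles of character sheaves on integral models were considered by Cunningham and Salmasian [CS]. Gaitsgory and Raskin [GR] use a similar specialization for automorphic sheaves. The calculation in Section 2 adapts Deodhar's decomposition [De] and the methods of [L1] and [L2, §28] to a base scheme.

We keep the notation of [L2]. In particular $\check Z^{\mathcal L}_{J,D}$ is the set of parabolic character sheaves attached to $\mathcal L$, and $(A:M)$ is the multiplicity of a simple object $A$ in a perverse sheaf $M$. We fix a prime $\ell$, invertible on all our schemes, and write $\mathcal D(X)$ for the constructible derived category with coefficients in $\bar{\mathbf Q}_\ell$. The *constituents* of a complex are the simple subquotients of its perverse cohomology sheaves. A full triangulated subcategory is *thick* if it is closed under direct summands.

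## Contents

1. Nearby cycles.
2. The complexes $K^{w,\mathcal L}$ over a base.
3. Reduction of character sheaves modulo $p$.
4. Induction, restriction and supports.
5. Unipotent character sheaves over $\mathbf Z[1/\ell]$.

## 1. Nearby cycles

**1.1.** Choose a pinning of $G^0$ and an element $d\in D$ which preserves it. Some power of $d$ lies in $G^0$ and is therefore central in $G^0$. So $\sigma=\mathrm{Ad}(d)$ has finite order on $G^0$.

The constructions of [L2, §§28–31] depend only on $D$ with its left and right actions of $G^0$. Hence we lose nothing by replacing $G$ by $G^0\rtimes\langle\sigma\rangle$. Since $\sigma$ is induced by an automorphism of the based root datum, this group is defined over $\mathbf Z$.

From now on $G^0$ is a pinned split reductive group scheme over $\mathbf Z$, $G=G^0\rtimes\langle d\rangle$, and $D=G^0d$. Here $\langle d\rangle$ is a finite cyclic group and $d$ acts by a pinned automorphism $\sigma$. The pinning provides $T\subset B=TU$, the opposite unipotent group $U^-$, root homomorphisms $x_{\pm\alpha}$ for the simple roots $\alpha$, and the Weyl group $\mathbf W$ with its set $\mathbf I$ of simple reflections.

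We choose representatives $\dot w\in G^0(\mathbf Z)$ for $w\in\mathbf W$. For $s\in\mathbf I$ we take $\dot s$ to be the image of $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ under the corresponding homomorphism $SL_2\to G^0$. The same letters are used after base change.

**1.2.** Our base scheme $S$ will be one of the following.

(A) $S=\mathrm{Spec}\,V$, where $V$ is a valuation ring of rank one whose fraction field $\mathbf K$ is algebraically closed of characteristic $0$ and whose residue field $\mathbf k$ has characteristic $p>0$, $p\ne\ell$. Any algebraically closed $\mathbf k$ of characteristic $p$ occurs: take for $\mathbf K$ an algebraic closure of the fraction field of its ring of Witt vectors.

(B) $S=\mathrm{Spec}\,\mathbf Z[1/\ell]$.

Schemes over $S$ are separated and of finite presentation, and $f$ always denotes the structure map. A *paving* of $X$ is a partition into locally closed subschemes $X_1,\dots,X_r$ such that each $X_1\cup\dots\cup X_i$ is closed.

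A complex on $S$ is *Tate* if it lies in the triangulated subcategory generated by the $\bar{\mathbf Q}_\ell(j)$, $j\in\mathbf Z$. In case (A) the ring $V$ is strictly henselian, so a Tate complex is a finite sum of shifts of the constant sheaf. Thus:

(a) *In case (A), restriction to either point of $S$ is fully faithful on Tate complexes.*

Let $T'$ be a split torus over $S$, and let $[e]:T'\to T'$ be the $e$-th power map. In case (A), a *Kummer system* on $T'$ is one of the rank one summands of $[e]_*\bar{\mathbf Q}_\ell$, for some $e$ prime to $p$. Restriction to the fibres identifies the Kummer systems with the objects of $\mathfrak s(T'_{\mathbf k})$, and also with the objects of $\mathfrak s(T'_{\mathbf K})$ of order prime to $p$; see [L2, 28.1]. In case (B), the only Kummer system allowed is $\bar{\mathbf Q}_\ell$.

Kummer systems are preserved by tensor products and by pullback under homomorphisms and translations. The pullback of $\mathcal L$ under multiplication is $\mathcal L\boxtimes\mathcal L$. Moreover:

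(b) *If $\mathcal L$ is a Kummer system on $T'$, then $f_!(\bar{\mathbf Q}_\ell\boxtimes\mathcal L)$, taken on $\mathbf A^a\times T'$, is Tate.*

This is clear if $\mathcal L$ is trivial. Otherwise the complex has zero stalks.

**1.3.** We abbreviate "universally locally acyclic over $S$" to ULA. We need the following known facts.

(a) *The ULA complexes on $X$ form a thick subcategory of $\mathcal D(X)$. They are preserved by Tate twists, change of base, smooth pullback, proper direct image and external tensor product. A complex is ULA if its pullback under a smooth surjection is ULA.* See [HS, §3].

(b) *The functor $\mathbb D=R\mathcal Hom(-,f^!\bar{\mathbf Q}_\ell)$ preserves ULA complexes, and on them it commutes with change of base.* See [HS, §3].

(c) *Let $\bar X$ be smooth over $S$, and let $j:X\to\bar X$ be the complement of a relative divisor with simple normal crossings. Let $\mathcal E$ be a local system on $X$ which is trivialized by a Galois covering of degree invertible on $S$. Then $j_!\mathcal E$ is ULA.* See [Il, 1.3.3].

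(d) *In case (A), $M\mapsto M_{\mathbf K}$ is an equivalence from the ULA complexes on $X$ to $\mathcal D(X_{\mathbf K})$. Its inverse, followed by restriction to $X_{\mathbf k}$, is the nearby cycles functor $\Psi:\mathcal D(X_{\mathbf K})\to\mathcal D(X_{\mathbf k})$. This functor is exact for the perverse $t$-structures.* See [HS, §§4, 6].

(e) *In case (B), if $M$ is ULA, then any subquotient of a perverse cohomology sheaf of $M_{\mathbf Q}$ is the generic fibre of a ULA complex.* See [HS, §6].

By (a), (b) and (d), $\Psi$ commutes with smooth pullback, proper direct image, external tensor product and duality. If $M$ is ULA, then $\Psi(M_{\mathbf K})=M_{\mathbf k}$.

In general $\Psi$ is neither full nor faithful, and it does not preserve simplicity. We will use the following criterion.

**Lemma 1.4.** *In case (A), let $\mathcal A$ be a set of ULA complexes on $X$. Let $\mathcal T_{\mathbf K}$ and $\mathcal T_{\mathbf k}$ be the thick subcategories generated by their generic and special fibres. Assume that*

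*(i) $f_!(M\otimes M')$ is Tate for all $M,M'\in\mathcal A$;*

*(ii) $\mathcal T_{\mathbf K}$ is stable under $\mathbb D$.*

*Then $\Psi$ restricts to an equivalence $\mathcal T_{\mathbf K}\to\mathcal T_{\mathbf k}$.*

For $M,M'\in\mathcal A$ and $i\in\mathbf Z$, adjunction gives
$$\mathrm{Hom}(M,(\mathbb DM')[i])=\mathrm{Hom}(f_!(M\otimes M'),\bar{\mathbf Q}_\ell[i]).$$
By 1.3(b) and base change for $f_!$, this identification is compatible with restriction to either fibre. By (i) and 1.2(a), both restriction maps are bijective on the right hand side. Hence $\Psi$ is bijective on $\mathrm{Hom}(M_{\mathbf K},(\mathbb DM'_{\mathbf K})[i])$.

The objects $M_{\mathbf K}$ generate $\mathcal T_{\mathbf K}$, and by (ii) so do the objects $\mathbb DM'_{\mathbf K}$. The five lemma, applied in each variable, shows that $\Psi$ is fully faithful on $\mathcal T_{\mathbf K}$.

Idempotents split in $\mathcal D(X_{\mathbf K})$, hence in $\mathcal T_{\mathbf K}$. So the essential image of $\mathcal T_{\mathbf K}$ is thick. It is contained in $\mathcal T_{\mathbf k}$ and contains the generators $M_{\mathbf k}$. The lemma follows.

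## 2. The complexes $K^{w,\mathcal L}$ over a base

**2.1.** In this section $S$ is as in either case of 1.2. Let $N$ be the group of elements of $G(\mathbf Z)$ which normalize $T$. For $n\in N$ let $C_n=UnTU$ be the corresponding Bruhat cell. The map
$$(U\cap nU^-n^{-1})\times T\times U\to C_n,\qquad (u,t,u')\mapsto untu',$$
is an isomorphism. If $u$ is allowed to range over all of $U$, the same formula defines a trivial bundle over $C_n$ whose fibre is an affine space.

Define $\phi_n:C_n\to T$ by $\phi_n(untu')=t$. This map is invariant under left and right multiplication by $U$, and $\phi_n(gt)=\phi_n(g)t$ for $t\in T$. Two cells $C_m,C_n$ are disjoint or equal. If they are equal, then $\phi_m$ and $\phi_n$ differ by a translation.

For a Kummer system $\mathcal L$ on $T$, let $F^{n,\mathcal L}$ be the extension by zero of $\phi_n^*\mathcal L$ to $G$.

Any $n\in N$ can be written as
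$$n=\dot s_1\cdots\dot s_rn_0,\tag{a}$$
where $s_1\cdots s_r$ is a reduced expression in $\mathbf W$ and $n_0\in N$ normalizes $B$.

**Lemma 2.2.** *$F^{n,\mathcal L}$ is ULA.*

Write $n$ as in 2.1(a), and let $P_i\supset B$ be the parabolic subgroup of semisimple rank one attached to $s_i$. Set $\bar X=P_1\times^B\cdots\times^BP_r$, or $\bar X=B$ if $r=0$. This scheme is smooth over $S$. The conditions $p_i\in B$ define the components of a relative divisor with simple normal crossings.

The map $\bar X\to G$, $(p_1,\dots,p_r)\mapsto p_1\cdots p_rn_0$, is proper. It maps the complement of this divisor isomorphically onto $C_n$. Now apply 1.3(c) and 1.3(a).

**2.3.** Fix $J\subset\mathbf I$. Let $P\supset B$ be the parabolic subgroup of type $J$, with unipotent radical $U_P$. Let $P$ act on $D/U_P$ by conjugation, and set
$$Z=G^0\times^P(D/U_P),\qquad \tilde Z=G^0\times^B(D/U_P).$$
The natural map $\pi:\tilde Z\to Z$ is proper. The geometric fibres of $Z$ are the varieties $Z_{J,D}$. If $J=\mathbf I$, then $Z=D$.

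Call a pair $(w,\mathcal L)$ *admissible* if $w\in\mathbf W$ and $\mathcal L$ is a Kummer system fixed by $\mathrm{Ad}(\dot wd)$. Put $n=\dot wd$. Conjugation by an element of $t_0U$, with $t_0\in T$, multiplies $\phi_n$ by $\mathrm{Ad}(n^{-1})(t_0)t_0^{-1}$. For an admissible pair, the pullback of $\mathcal L$ under this endomorphism of $T$ is trivial. Hence $F^{n,\mathcal L}$ is equivariant for conjugation by $B$, as well as for right multiplication by $U_P$.

It follows that $\bar{\mathbf Q}_\ell\boxtimes F^{n,\mathcal L}$ descends along the smooth surjection $G^0\times D\to\tilde Z$ to a $G^0$-equivariant sheaf $\tilde F$. We define
$$K^{w,\mathcal L}=\pi_!\tilde F\in\mathcal D(Z).$$
On each geometric fibre, $\tilde F$ is the extension by zero of the local system $\tilde{\mathcal L}$ of [L2, 28.7]. From 2.2 and 1.3(a) we obtain:

(a) *$K^{w,\mathcal L}$ is ULA. Its geometric fibres are the complexes $K^{w,\mathcal L}_{J,D}$ of* [L2, 28.12].

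Set $\hat Z=G^0\times^PD$. We identify it with $G^0/P\times D$ by $(h,g)\mapsto(hP,hgh^{-1})$. The map $\hat Z\to Z$ is a bundle with affine spaces as fibres. Let $\hat K^{w,\mathcal L}$ be the pullback of $K^{w,\mathcal L}$ to $\hat Z$.

**2.4.** A morphism $\gamma:X\to G$ is *elementary* if there is an isomorphism $X\cong\mathbf A^a\times T'$, with $T'$ a split torus, under which
$$\gamma=v_1\,m\,\chi\,v_2.$$
Here $v_1,v_2:X\to U$ are morphisms, $m\in N$, and $\chi$ is the projection to $T'$ followed by a homomorphism $T'\to T$.

A morphism $\gamma:X\to G$ is *good* if $X$ has a paving on each piece of which $\gamma$ is elementary.

**Lemma 2.5.** *If $\gamma:X\to G$ is good and $n\in N$, then the morphism $X\times U\to G$, $(z,u)\mapsto\gamma(z)un$, is good.*

Let $s\in\mathbf I$, with simple root $\alpha$. We first show:

(a) *The morphism $X\times\mathbf A^1\to G$, $(z,a)\mapsto\gamma(z)x_\alpha(a)\dot s$, is good.*

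We may assume that $\gamma=v_1m\chi v_2$ is elementary. Let $U'\subset U$ be the product of the positive root subgroups other than that of $\alpha$. It is normal in $U$ and is normalized by $\dot s$. We have $v_2(z)x_\alpha(a)\in x_\alpha(a+b(z))U'$ for some function $b$ on $X$. Take $\alpha(\chi(z))(a+b(z))$ as a new coordinate, and call it $a$ again. Our morphism becomes
$$v_1\,m\,x_\alpha(a)\,\dot s\;s(\chi)\,v_3,$$
where $v_3$ takes values in $U$.

If $m(\alpha)>0$, then $mx_\alpha(a)m^{-1}\in U$. So the morphism is elementary, with $m\dot s$ in place of $m$.

Suppose that $m(\alpha)<0$. The morphism is elementary on the closed piece $a=0$. On the open piece $a\ne0$ we use the identity
$$x_\alpha(a)\dot s=x_{-\alpha}(a^{-1})\,\check\alpha(a)\,x_\alpha(-a^{-1}),$$
which holds in $SL_2$ over any ring. Since $mx_{-\alpha}(a^{-1})m^{-1}\in U$, the morphism is elementary on this piece too, with torus $T'\times\mathbf G_m$ and homomorphism $\check\alpha(a)s(\chi)$. Thus (a) holds.

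Now write $n$ as in 2.1(a), and let $\alpha_i$ be the simple root of $s_i$. The map
$$(a_1,\dots,a_r,u')\mapsto x_{\alpha_1}(a_1)\dot s_1\cdots x_{\alpha_r}(a_r)\dot s_r\,n_0\,u'$$
is an isomorphism $\mathbf A^r\times(U\cap n^{-1}Un)\to Un$. Apply (a) $r$ times. Right multiplication by $n_0u'$ preserves elementary morphisms, because $n_0$ normalizes $U$ and $T$. The lemma follows.

**Proposition 2.6.** *If $(w,\mathcal L)$ and $(w',\mathcal L')$ are admissible, then $f_!(K^{w,\mathcal L}\otimes K^{w',\mathcal L'})$ is Tate.*

Put $n=\dot wd$, $n'=\dot w'd$, $F=F^{n,\mathcal L}$ and $F'=F^{n',\mathcal L'}$. Pulling back along a bundle of affine spaces changes $f_!$ only by a shift and a twist. So we may work on $\hat Z$.

By the Künneth formula, we must compute $f_!$ on the scheme
$$\{(hB,h'B,g)\in G^0/B\times G^0/B\times D;\ h^{-1}h'\in P\}$$
for the sheaf given, in terms of local sections $h,h'$, by $F(h^{-1}gh)\otimes F'(h'^{-1}gh')$.

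The scheme of pairs $(hB,h'B)$ with $h^{-1}h'\in P$ has a paving by affine spaces indexed by $(y,x)\in\mathbf W\times\mathbf W_J$. On the piece $(y,x)$ we can take
$$h=u\dot yu',\quad h'=h\dot x,\qquad u\in U\cap\dot yU^-\dot y^{-1},\quad u'\in U\cap\dot xU^-\dot x^{-1}.$$
Use $h^{-1}gh$ as a coordinate in place of $g$. It is then enough to prove that, for each $x\in\mathbf W_J$, the sheaf
$$F(g)\otimes F'(\dot x^{-1}g\dot x)$$
on $D$ has Tate direct image under $f_!$.

This sheaf is supported on $C_n$. We pull it back to $U\times U\times T$ by $g=u_1nu_2t$, which is again a bundle of affine spaces. It becomes
$$\mathcal L(t)\otimes F'\big(\gamma(u_1,u_2)\cdot\dot x^{-1}t\dot x\big),\qquad \gamma(u_1,u_2)=\dot x^{-1}u_1nu_2\dot x.\tag{a}$$

The morphism $\gamma$ is good, by two applications of 2.5 starting from the constant map $\dot x^{-1}$. Let $\mathbf A^a\times T'$ be a piece on which $\gamma=v_1m\chi v_2$. If $C_m\ne C_{n'}$, then (a) is zero on $\mathbf A^a\times T'\times T$. If $C_m=C_{n'}$, then (a) is isomorphic there to $\mathcal L(t)\otimes\mathcal L'(\chi\cdot\dot x^{-1}t\dot x)$, which is pulled back from a Kummer system on $T'\times T$. The proposition now follows from 1.2(b).

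**Proposition 2.7.** *Let $J=\mathbf I$, and let $*$ denote convolution on $G$, defined by direct image with compact supports. Then $K^{w,\mathcal L}*K^{w',\mathcal L'}$ is ULA for all admissible pairs $(w,\mathcal L)$, $(w',\mathcal L')$.*

Keep the notation $n,n',F,F'$ of 2.6, and put $K'=K^{w',\mathcal L'}$. The convolution is the direct image of a complex under the proper map $G^0/B\times G\to G$. Since $K'$ is equivariant, the pullback of that complex under $(h,g)\mapsto(hB,hgh^{-1})$ is $\bar{\mathbf Q}_\ell\boxtimes(F*K')$. So it is enough to show that $F*K'$ is ULA.

Use the Bruhat decomposition of $G^0/B$ in the definition of $K'$. Up to shifts and twists, $K'$ is an iterated extension of the direct images of $\bar{\mathbf Q}_\ell\boxtimes F'$ under the maps
$$U\times D\to D,\qquad (u,g')\mapsto u\dot xg'\dot x^{-1}u^{-1}\qquad(x\in\mathbf W).$$

Parametrize $C_n$ and $C_{n'}$ by $u_1ntu_2$ and $u_3n't'u_4$. In the product, absorb the first factor $u$ into $u_2$. Then move $t$ and $t'$ to the right, conjugating the unipotent variables as they pass. We are reduced to the direct image of $\mathcal L(t)\otimes\mathcal L'(t')$ under a map
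$$U^5\times T^2\to G,\qquad u_1\cdot(nu_2\dot xu_3n'u_4\dot x^{-1})\cdot\theta(t)\theta'(t')\cdot u_5,$$
where $\theta,\theta'$ are automorphisms of $T$.

The expression in parentheses is good, by 2.5. Consider a piece $X_0$ on which it equals $v_1m\chi v_2$. After a change of the variables $u_1,u_5$, the map is $u_1mt''u_5$ with $t''=\chi\,\theta(t)\theta'(t')$. Take $t''$ as a coordinate in place of $t$. The sheaf is then the external product of a Kummer system $\mathcal L''(t'')$ with a sheaf on $X_0\times T$ of the kind in 1.2(b).

The direct image is therefore the tensor product of $F^{m,\mathcal L''}$ with a Tate complex. It is ULA by 2.2, and the proposition follows.

## 3. Reduction of character sheaves modulo $p$

**3.1.** In Sections 3 and 4 the base is as in 1.2(A). We first record two consequences of [L2, §28], valid over any algebraically closed field.

(a) *For fixed $\mathcal L$, the thick subcategory generated by the $K^{w,\mathcal L}_{J,D}$ consists of the complexes all of whose constituents lie in $\check Z^{\mathcal L}_{J,D}$.*

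One inclusion holds by definition. For the other, let $A\in\check Z^{\mathcal L}_{J,D}$. By [L2, 28.12(b), 28.13], a shift of $A$ is a direct summand of some $\bar K^{\mathbf s,\mathcal L}_{J,D}$. The triangles leading to [L2, 28.13(b)] build this complex from complexes $K^{\mathbf s',\mathcal L}_{J,D}$, where $\mathbf s'$ is a sequence of simple reflections.

If $\mathbf s'$ is reduced, then $K^{\mathbf s',\mathcal L}_{J,D}$ is one of the $K^{w,\mathcal L}_{J,D}$, by [L2, 28.13(a)]. Otherwise the same result allows us to assume that two consecutive terms of $\mathbf s'$ coincide. The triangles leading to [L2, 28.13(d),(e),(f)] then build the complex from those attached to shorter sequences. So (a) follows by induction.

(b) *Verdier duality takes $\check Z^{\mathcal L}_{J,D}$ to $\check Z^{\mathcal L^{-1}}_{J,D}$.*

Indeed, $\bar K^{\mathbf s,\mathcal L}_{J,D}$ is a proper direct image of an intersection complex, so its dual is a shift of $\bar K^{\mathbf s,\mathcal L^{-1}}_{J,D}$.

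**Lemma 3.2.** *Let $\mathcal L\in\mathfrak s(T_{\mathbf K})$ have order divisible by $p$. Then $\Psi A=0$ for every $A\in\check Z^{\mathcal L}_{J,D}$.*

Write the order of $\mathcal L$ as $e=p^ae'$ with $e'$ prime to $p$. The morphism $[e]:T\to T$ is finite over $V$, so $[e]_*\bar{\mathbf Q}_\ell$ is ULA. Its generic fibre is the direct sum of all objects of $\mathfrak s(T_{\mathbf K})$ of order dividing $e$. Its special fibre is a local system of rank $(e')^{\dim T}$, because $[p^a]$ is a universal homeomorphism of $T_{\mathbf k}$. The summands of order dividing $e'$ already account for this rank. Hence $\Psi\mathcal L=0$.

Define $F^{n,\mathcal L}$ on $G_{\mathbf K}$ as in 2.1. The torsor $G\to G/T$ is locally trivial over $V$. On a trivializing open set $X\times T$, the sheaf $F^{n,\mathcal L}$ is the external product of a sheaf on $X_{\mathbf K}$ with $\mathcal L$. Hence $\Psi F^{n,\mathcal L}=0$.

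Since $\Psi$ commutes with smooth pullback and proper direct image, the construction in 2.3 gives $\Psi K^{w,\mathcal L}_{J,D}=0$. As $\Psi$ is $t$-exact, it kills all constituents of this complex. The lemma follows.

**3.3.** Let $\Sigma_{\mathbf K}$ be the set of isomorphism classes of parabolic character sheaves on $Z_{\mathbf K}$ attached to some $\mathcal L$ of order prime to $p$. Let $\Sigma_{\mathbf k}$ be the set of isomorphism classes of all parabolic character sheaves on $Z_{\mathbf k}$.

Let $\mathcal C_{\mathbf K}\subset\mathcal D(Z_{\mathbf K})$ and $\mathcal C_{\mathbf k}\subset\mathcal D(Z_{\mathbf k})$ be the full subcategories of complexes with constituents in $\Sigma_{\mathbf K}$ and $\Sigma_{\mathbf k}$ respectively.

**Theorem 3.4.** *(a) $\Psi:\mathcal C_{\mathbf K}\to\mathcal C_{\mathbf k}$ is a $t$-exact equivalence.*

*(b) $A\mapsto\Psi A$ is a bijection $\Sigma_{\mathbf K}\to\Sigma_{\mathbf k}$. All other parabolic character sheaves on $Z_{\mathbf K}$ are killed by $\Psi$.*

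*(c) For $A\in\Sigma_{\mathbf K}$, any admissible $(w,\mathcal L)$ and any $i\in\mathbf Z$,*
$$(A:{}^pH^i(K^{w,\mathcal L}_{\mathbf K}))=(\Psi A:{}^pH^i(K^{w,\mathcal L}_{\mathbf k})).$$
*In particular, $A$ is attached to $\mathcal L$ if and only if $\Psi A$ is.*

Let $\mathcal A$ be the set of all $K^{w,\mathcal L}$ with $(w,\mathcal L)$ admissible. These complexes are ULA by 2.3(a). By 3.1(a), their fibres generate $\mathcal C_{\mathbf K}$ and $\mathcal C_{\mathbf k}$. The two hypotheses of 1.4 hold by 2.6 and 3.1(b). Together with 1.3(d), this gives (a).

Both categories are stable under perverse truncation, so $\Psi$ induces an equivalence between their hearts. These hearts are closed under subquotients in the categories of all perverse sheaves. Their simple objects are therefore the elements of $\Sigma_{\mathbf K}$ and $\Sigma_{\mathbf k}$. This and 3.2 give (b).

Finally, $\Psi\,{}^pH^i(K^{w,\mathcal L}_{\mathbf K})={}^pH^i(K^{w,\mathcal L}_{\mathbf k})$. An equivalence of abelian categories preserves multiplicities, so (c) holds.

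**Corollary 3.5.** *Let $\mathcal C^{G^0}_{\mathbf K}$ and $\mathcal C^{G^0}_{\mathbf k}$ be the full subcategories of the $G^0$-equivariant derived categories whose objects have underlying complex in $\mathcal C_{\mathbf K}$ and $\mathcal C_{\mathbf k}$. Then $\Psi$ induces an equivalence $\mathcal C^{G^0}_{\mathbf K}\to\mathcal C^{G^0}_{\mathbf k}$.*

Here we regard the derived categories as $\infty$-categories, as in [HS]. By smooth descent, the equivariant category is the limit of the categories $\mathcal D((G^0)^r\times Z)$, $r\ge0$, under pullback along the face maps of the action. The face maps are smooth, so $\Psi$ gives a morphism between the diagrams for $\mathbf K$ and for $\mathbf k$.

On each fibre, let $\mathcal C_r$ be the thick subcategory generated by the complexes $\bar{\mathbf Q}_\ell\boxtimes K^{w,\mathcal L}$ on $(G^0)^r\times Z$. The $K^{w,\mathcal L}$ are equivariant, so the face maps carry generators to generators. The limit of the $\mathcal C_r$ is $\mathcal C^{G^0}$.

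The Bruhat decomposition shows that $f_!\bar{\mathbf Q}_\ell$ is Tate for the scheme $G^0$. Hence 1.4 applies for every $r$, by 2.6 and 3.1(b). So $\Psi$ is an equivalence on each $\mathcal C_r$, and therefore on the limit.

## 4. Induction, restriction and supports

**4.1.** In this section $\Sigma_{\mathbf K}$ and $\mathcal C_{\mathbf K}$ refer to $Z=D$.

Let $J\subset\mathbf I$ be stable under $\sigma$. Let $L\supset T$ be the Levi subgroup of the corresponding parabolic $P$, and set $D'=Ld$. Any parabolic subgroup normalized by an element of $D$ is conjugate to such a $P$. The results of Section 3 apply also to $D'$.

We write $\mathrm{ind}$ and $\mathrm{res}$ for the functors $\mathrm{ind}_{D'}^D$ and $\mathrm{res}_D^{D'}$. We use the following results of [L2, 30.6, 31.14, 31.15]. Here $A$ and $A'$ are character sheaves on $D$ and $D'$ over any algebraically closed field.

(a) *$\mathrm{ind}\,A'$ is perverse. The complex $\mathrm{res}\,A$ is a direct sum of character sheaves, in which $A'$ has multiplicity $\dim\mathrm{Hom}(A,\mathrm{ind}\,A')$. The sheaf $A$ is cuspidal if and only if $\mathrm{res}\,A=0$ for all $P\ne G^0$.*

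**Theorem 4.2.** *Let $A\in\Sigma_{\mathbf K}$, and let $A'$ be a character sheaf on $D'_{\mathbf K}$.*

*(a) $\Psi(\mathrm{ind}\,A')\cong\mathrm{ind}(\Psi A')$.*

*(b) $\Psi(\mathrm{res}\,A)\cong\mathrm{res}(\Psi A)$. Moreover $A$ is cuspidal if and only if $\Psi A$ is cuspidal.*

*(c) For $e$ prime to $p$, the traces $\zeta^A$ and $\zeta^{\Psi A}$ on $H_e[D]$, defined in* [L2, 31.7]*, coincide.*

*(d) For $M,M'\in\mathcal C_{\mathbf K}$ there is a natural isomorphism $\Psi(M*M')\cong\Psi M*\Psi M'$.*

Consider the diagram over $V$
$$D'\xleftarrow{\ a\ }G^0\times Pd\xrightarrow{\ b\ }G^0\times^PPd\xrightarrow{\ c\ }D.$$
By definition $\mathrm{ind}\,A'=c_!\tilde A'$, where $\tilde A'$ is the perverse sheaf with $b^*\tilde A'\cong a^*A'$ up to shift. The maps $a,b$ are smooth with connected fibres, and $c$ is proper. This gives (a).

Next we show that if $A'$ is attached to $\mathcal L$, then so are all constituents of $\mathrm{ind}\,A'$. The variety $G^0\times^PPd$ is closed in the variety $\hat Z$ formed for $J$. For $w\in\mathbf W_J$, the complex $\hat K^{w,\mathcal L}$ is supported on it, and base change gives $b^*\hat K^{w,\mathcal L}\cong a^*K^{w,\mathcal L}_{D'}$. Hence $\tilde A'$ is a constituent of some $\hat K^{w,\mathcal L}$.

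By 3.1(a), pulled back to $\hat Z$, the sheaf $\tilde A'$ lies in the thick subcategory generated by the $\hat K^{y,\mathcal L}$. The direct image of $\hat K^{y,\mathcal L}$ on $D$ is $K^{y,\mathcal L}_D$. Our claim follows.

We now prove (b). If $\Psi A'=0$, then $\Psi(\mathrm{ind}\,A')=0$ by (a). Since $\Psi A\neq0$, the sheaf $A$ is not a subobject of $\mathrm{ind}\,A'$. By 4.1(a), $A'$ does not occur in $\mathrm{res}\,A$.

If $\Psi A'\ne0$, then $\mathrm{ind}\,A'\in\mathcal C_{\mathbf K}$ by the claim. So 3.4(a) gives
$$\mathrm{Hom}(A,\mathrm{ind}\,A')=\mathrm{Hom}(\Psi A,\mathrm{ind}\,\Psi A').$$
By 4.1(a) and 3.4(b) for $D'$, the semisimple perverse sheaves $\Psi(\mathrm{res}\,A)$ and $\mathrm{res}(\Psi A)$ have the same multiplicities. We have also seen that $\Psi$ kills no summand of $\mathrm{res}\,A$. Hence $\mathrm{res}\,A=0$ if and only if $\mathrm{res}(\Psi A)=0$, and (b) follows.

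In (c), the algebras $H_e$ over the two fields are identified by 1.2. The trace $\zeta^A$ is determined by the numbers $(A:{}^pH^i(\bar K^{\mathbf s,\mathcal L}_D))$. By 3.4, it is enough to show that $\Psi$ takes $\bar K^{\mathbf s,\mathcal L}_D$ over $\mathbf K$ to the same complex over $\mathbf k$.

The formulas of [L2, 28.8, 28.9] make sense over $V$. They give a smooth scheme $\bar Z^{\mathbf s}$, the complement $j:Z^{\mathbf s}\to\bar Z^{\mathbf s}$ of a relative divisor with simple normal crossings, and a local system $\tilde{\mathcal L}$ on $Z^{\mathbf s}$ of order dividing $e$. By 1.3(c), $\Psi j_!\tilde{\mathcal L}_{\mathbf K}=j_!\tilde{\mathcal L}_{\mathbf k}$. By duality the same holds for $j_*$.

After a shift, the intersection complex is the image of the map of perverse sheaves $j_!\tilde{\mathcal L}\to j_*\tilde{\mathcal L}$. So the exact functor $\Psi$ preserves it. Taking the proper direct image to $D$ gives (c).

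For (d), let $\tilde M,\tilde M'$ be the ULA extensions of $M,M'$. By 1.3(d) and 3.1(a), they lie in the thick subcategory generated by the $K^{w,\mathcal L}$. So $\tilde M*\tilde M'$ is ULA, by 2.7. Its two fibres are $M*M'$ and $\Psi M*\Psi M'$. This gives (d) and ends the proof.

**4.3.** By 3.4(c) and 4.2, a parametrization of the unipotent character sheaves in one characteristic gives one in every characteristic, together with their multiplicities and induction series. This applies in particular to the classification in [L2, X], which was obtained under a restriction on the characteristic.

The next result shows how the supports vary.

**Corollary 4.4.** *Assume that $G^0$ is semisimple, and let $A\in\Sigma_{\mathbf K}$ be cuspidal. The semisimple parts of the elements of $\mathrm{supp}\,A$ all have the same finite order $\nu(A)$. The semisimple parts of the elements of $\mathrm{supp}\,\Psi A$ have order equal to the part of $\nu(A)$ prime to $p$.*

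*In particular, $\Psi A$ is supported on unipotent elements if and only if $\nu(A)$ is a power of $p$.*

By [L2, 28.15, 30.2], $\mathrm{supp}\,A$ is the closure of the $G^0$-class of an isolated element $g$. In characteristic $0$ this means that $Z_G(g_s)^0$ is semisimple; see [L2, §2]. The identity component of the closure of $\langle g_s\rangle$ is a central torus of that group, so it is trivial. Hence $g_s$ has finite order $\nu$.

Choose a closed embedding $\rho:G\to GL_r$ over $\mathbf Z$. The characteristic polynomial of $\rho$ is constant on $\mathrm{supp}\,A$. Its roots generate the group of $\nu$-th roots of unity, so it is a polynomial $Q$ with coefficients in $V$. This gives the first assertion.

Let $Y\subset D$ be the closed subscheme over $V$ on which the characteristic polynomial of $\rho$ equals $Q$. The sheaf $A$ vanishes on the generic fibre of $D-Y$. So $\Psi A$ vanishes on the special fibre of $D-Y$.

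Thus every element of $\mathrm{supp}\,\Psi A$ has as characteristic polynomial the reduction of $Q$. The roots of this reduction generate a cyclic group whose order is the part of $\nu$ prime to $p$. Since $\Psi A\ne0$, the corollary follows.

**4.5.** Let $A$ be a cuspidal unipotent character sheaf. By 4.4, the set of primes at which $A$ acquires unipotent support consists of all primes if $\nu(A)=1$, consists of a single prime if $\nu(A)>1$ is a prime power, and is empty otherwise. For connected groups, these three possibilities were read off from the classification in [L4, §§10, 11].

The functor $\Psi$ need not preserve individual stalks. Our results therefore do not assert that Green functions are independent of the characteristic.

## 5. Unipotent character sheaves over $\mathbf Z[1/\ell]$

**5.1.** We now take $S=\mathrm{Spec}\,\mathbf Z[1/\ell]$, with $J\subset\mathbf I$ arbitrary. Let $\Sigma^1$ be the finite set of isomorphism classes of unipotent parabolic character sheaves on $Z_{\bar{\mathbf Q}}$.

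**Theorem 5.2.** *For each $A\in\Sigma^1$ there is a ULA complex $A_S$ on $Z$ whose fibre over $\bar{\mathbf Q}$ is isomorphic to $A$. For any algebraically closed field $\mathbf k$ of characteristic different from $\ell$, the map $A\mapsto(A_S)_{\mathbf k}$ is a bijection from $\Sigma^1$ onto the set of isomorphism classes of unipotent parabolic character sheaves on $Z_{\mathbf k}$.*

Choose a sequence $\mathbf s$ in $\mathbf I$ such that $A$ is a constituent of $\bar K^{\mathbf s,\bar{\mathbf Q}_\ell}_{J,D}$. Let $\bar K$ be the direct image of the constant sheaf under the proper map $\bar Z^{\mathbf s}\to Z$, formed over $S$. Since $\bar Z^{\mathbf s}$ is smooth over $S$, the complex $\bar K$ is ULA and is self-dual up to a shift and a twist.

For trivial $\mathcal L$, the partitions and fibrations used in 3.1(a) are defined over $\mathbf Q$. So $\bar K_{\mathbf Q}$ lies in the triangulated category generated by the twists of the $K^{w,\bar{\mathbf Q}_\ell}_{\mathbf Q}$. By 2.6, all composition factors of the $\mathrm{Gal}(\bar{\mathbf Q}/\mathbf Q)$-module
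$$\mathrm{End}(\bar K_{\bar{\mathbf Q}})=H^0_c(Z_{\bar{\mathbf Q}},\bar K\otimes\mathbb D\bar K)^*$$
are powers of the cyclotomic character.

Choose $i$ such that $A$ occurs in $M_{\bar{\mathbf Q}}$, where $M={}^pH^i(\bar K_{\mathbf Q})$. By the decomposition theorem, $E=\mathrm{End}(M_{\bar{\mathbf Q}})$ is a semisimple algebra and a quotient of $\mathrm{End}(\bar K_{\bar{\mathbf Q}})$.

Let $\Gamma\subset\mathrm{Aut}(E)$ be the Zariski closure of the image of the Galois group. The cyclotomic character has Zariski dense image in $\mathbf G_m$. So $\Gamma$ is an extension of a quotient of $\mathbf G_m$ by a unipotent group over $\bar{\mathbf Q}_\ell$. In particular, $\Gamma$ is connected and solvable.

Being connected, $\Gamma$ preserves the simple factor of $E$ which corresponds to $A$. The minimal right ideals of that factor form a projective space. By Borel's fixed point theorem, $\Gamma$ preserves one of them, say $\mathfrak r$.

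Regard $\mathfrak r$ as a local system on $\mathrm{Spec}\,\mathbf Q$. Evaluation is then a morphism $f^*\mathfrak r\otimes M\to M$ of perverse sheaves on $Z_{\mathbf Q}$. Its image is a perverse subsheaf of $M$ which becomes isomorphic to $A$ over $\bar{\mathbf Q}$. By 1.3(e), this image is the generic fibre of a ULA complex $A_S$. This proves the first assertion.

Extension of scalars between algebraically closed fields is fully faithful and $t$-exact, and it preserves the complexes $K^{w,\bar{\mathbf Q}_\ell}$. As in the proof of 3.4, it therefore induces a bijection on unipotent parabolic character sheaves. This settles the second assertion when $\mathbf k$ has characteristic $0$.

If $\mathbf k$ has characteristic $p>0$, choose $V$ as in 1.2(A) with residue field $\mathbf k$. The pullback of $A_S$ to $V$ is ULA, so $(A_S)_{\mathbf k}=\Psi((A_S)_{\mathbf K})$. The second assertion now follows from 3.4(b),(c).
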